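\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\Ss{{\mathbb S}}
\def\EE{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cJ{{\mathcal J}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Minimality and stability of the hedgehog $x/|x|$\\ for the $p$-energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $x/|x|$ is the unique minimizer of the $p$-energy among maps from the unit ball of $\RR^n$ to $\Ss^{n-1}$ with the same boundary values, for every $n\ge2$ and every real $p\in(1,n)$. Moreover, the excess energy controls the square of the distance to $x/|x|$. For $p=2$ we find the optimal stability estimate in the energy norm in every dimension $n\geq 3$. This proves a conjecture of Bousquet and Lamy for $n=3$ and answers their question for $n=5,6$.
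\end{abstract}

\section{Introduction}

This paper deals with unit vector fields on the unit ball $B\subset\RR^n$ and with their $p$-energy
\[
E_p(u)=\int_B|\nabla u|^p\,dx,\qquad 1<p<n .
\]
The object of study is the simplest point defect, the \emph{hedgehog}
\[
u_*(x)=\frac{x}{|x|},
\]
which is a critical point of $E_p$ for every $p$. We show that it is always the global minimizer for its own boundary values, and we estimate how far from it a map of almost minimal energy can be. The estimates come from Hardy-type decompositions, the tool with which Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ} proved the local stability of the melting hedgehog in the Landau--de Gennes theory.

The history of the problem is recalled first. The results are stated in subsection~\ref{sec:main}.

\subsection{Background and motivation}

The hedgehog is the model singularity of harmonic and $p$-harmonic maps. For $n=3$ and $p=2$ it describes a point defect of a nematic liquid crystal. Its minimality for $p=2$ was proved by J\"ager and Kaul \cite{JK} for $n\ge7$, by Brezis, Coron and Lieb \cite{BCL} for $n=3$, and by Lin \cite{Lin} for all $n\ge3$. Coron and Gulliver \cite{CG} and Avellaneda and Lin \cite{AL} treated all \emph{integer} exponents $p\le n-1$.

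Non-integer exponents are harder, because no minor of $\nabla u$ has the homogeneity of the energy. Hardt, Lin and Wang \cite{HLW} settled the range $n-1<p<n$ using the regularity theory of minimizers. Wang \cite{Wang} and Hong \cite{Hong1} covered the case where $n\ge7$ and $p\geq 2$ is sufficiently far below $n$. The full range $1<p\le n-1$ was stated in \cite{Hong2}. However, Bourgoin \cite{Bou} pointed out that the argument there relies on the minimality of $u_*$ for $\int|x|^{2-p}|\nabla u|^2$, which fails for many values of $p$. He recorded the non-integer case as open, and to our knowledge it has remained so. A first instance is $n=4$, $2<p<3$.

The quantitative question was raised recently, for $p=2$, by Bousquet and Lamy \cite{BL}. For $n=3$ they conjectured that
\begin{equation}\label{conj}
E_2(u)-E_2(u_*)\ \ge\ c\,\inf_{a\in B}\int_B|\nabla u-\nabla u_*(\cdot-a)|^2\,dx
\end{equation}
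for all competitors \cite[Conjecture 1.5]{BL}. They proved this for maps with a single singular point, with $c=1/21$, and with $c=1/9$ if that point is the origin. They also noted that the estimate with $a=0$ is false for $n=3,4$, is true for $n\ge7$ by \cite{Hong1}, and is open for $n=5,6$ \cite[Remark 1.6]{BL}.

\subsection{Main results}\label{sec:main}

We extend every competitor by $u_*$ outside $B$, and set
\[
\cA_p(n)=\{u\in W^{1,p}_{\rm loc}(\RR^n;\Ss^{n-1}):\ u=u_*\text{ in }\RR^n\setminus B\},\qquad
\delta_p(u)=E_p(u)-E_p(u_*).
\]
We write $u_a=u_*(\cdot-a)$ for the translates of the hedgehog.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $1<p<n$ and $s=\min\{p,2\}$. There is $c=c(n,p)>0$ such that
\[
\delta_p(u)\ \ge\ c\,\|u-u_*\|_{L^s(B)}^2\qquad\text{for all }u\in\cA_p(n).
\]
In particular, $u_*$ is the unique minimizer of $E_p$ in $\cA_p(n)$.
\end{theorem}

\begin{remark}\rm
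The exponent $2$ cannot be lowered: a smooth perturbation of size $t$ supported away from the origin has $\delta_p=O(t^2)$. Since minimality for $p=1$ is contained in \cite{CG}, the hedgehog is minimizing for every $p\geq1$ for which it has finite energy.
\end{remark}

For the Dirichlet energy we determine the best constants.

\begin{theorem}\label{thm:sharp}
Let $n\ge3$, $u\in\cA_2(n)$ and $\delta=\delta_2(u)$.
\begin{enumerate}
\item[\rm(i)] If $n=3$, there is $a\in\overline B$ such that
\[
\delta\ \ge\ \frac19\int_{\RR^3}|\nabla u-\nabla u_a|^2\,dx .
\]
Thus \eqref{conj} holds with $c=1/9$. It fails for every larger $c$.
\item[\rm(ii)] If $n\ge5$, then
\[
\delta\ \ge\ \frac{(n-4)^2}{4}\int_B\frac{|u-u_*|^2}{|x|^2}\,dx,\qquad
\delta\ \ge\ \frac{(n-4)^2}{(n-2)^2+8}\int_B|\nabla u-\nabla u_*|^2\,dx .
\]
Both constants are optimal.
\item[\rm(iii)] If $n=4$ and $u\neq u_*$, then, with an absolute constant $C$,
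\[
\int_B|\nabla u-\nabla u_*|^2\,dx\ \le\ C\,\delta\,\log^2(e+1/\delta).
\]
The order of the right-hand side as $\delta\to0$ is optimal, and \eqref{conj} fails for every $c>0$.
\end{enumerate}
\end{theorem}

We do not determine the optimal constants for $p\ne2$.

\subsection{Comparison with Landau--de Gennes and Ginzburg--Landau systems}

In \cite{INSZ} the second variation is written in a frame adapted to the hedgehog. Each component is then factored by a positive function built from the radial profile, which turns indefinite terms into squares. For the Ginzburg--Landau vortex in a ball, global minimality was recently proved in \cite{CLWY} for $n=2$ and in \cite{IN} for all $n\ge2$.

Our problem has no radial profile, and it is invariant under dilations. Two new difficulties follow. First, when $p>n-2$, the defect can be displaced at a cost much smaller than the natural one for the scale of the displacement. The centre of the Hardy decomposition must then be chosen in terms of the competitor, which may have many singularities. Second, for $p=2$ and $n\geq4$, the optimal constants require a decomposition of the full nonlinear energy, in a frame adapted to the competitor.

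\subsection{Sketch of the method}

In Section~\ref{sec:centre} we consider maps from $\RR^{k+1}$ to $\Ss^k$, with $k\le p<k+1$. The main point is that there is always a \emph{good centre}: a point such that the image of every sphere centred there has area at least $|\Ss^k|$, counted with multiplicity. This holds even though many of these spheres may have degree zero. The proof, postponed to Section~\ref{sec:proofcentre}, uses the uncrossing argument for cut functions from combinatorial optimization (see e.g.\ \cite{PR}). Flows and cuts were used earlier for vector fields with integer fluxes by Petrache \cite{Pet}.

Around the good centre, Hardy's decomposition gives stability. This step follows the argument of \cite[Section 2]{BL} for maps with one singularity. We also find that $u_*$ minimizes the integral of the \emph{Jacobian} raised to the power $p/k$. This is stronger than the minimality proved in \cite{HLW}.

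In Section~\ref{sec:average} we reduce the general case to the previous one by the method of Coron and Gulliver \cite{CG}, which averages over projections of $\Ss^{n-1}$ onto great $k$-spheres. For $p\le2$ the integrand $|\nabla u|^p$ itself can be averaged, so that minimality can be deduced from \cite{CG} and \cite{HLW}. For $p>2$, Jensen's inequality goes the wrong way for this integrand. It goes the right way for the Jacobian, and this is why the stronger statement is needed.

Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}. For $n\ge4$ we combine Lin's null Lagrangian \cite{Lin} with a nonlinear Hardy decomposition.

Throughout, $c$ and $C$ denote positive constants that depend only on the dimension and on $p$.

\section{A good centre. Stability for exponents close to the dimension}\label{sec:centre}

In this section $k\ge1$ is an integer, $k\le p<k+1$, $p>1$, and $B\subset\RR^{k+1}$. For a linear map $\xi$ with values in a $k$-dimensional Euclidean space, we put
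\[
\cJ(\xi)=(\det\xi\xi^t)^{1/2}.
\]
Restricting $\xi$ to a subspace does not increase $\cJ(\xi)$ or $|\xi|$, and $\cJ(\xi)^{2/k}\le|\xi|^2/k$. We view $\nabla w(y)$ as a map into the tangent space of $\Ss^k$ at $w(y)$. Given a point $a$, we use polar coordinates $y=a+r\omega$ and write $\nabla_\omega$ for the gradient on $\Ss^k$.

\subsection{The good centre}

We call $w\in\cA_p(k+1)$ \emph{regular} if it is smooth outside a finite subset of $B$.

\begin{proposition}\label{prop:centre}
If $w$ is regular, there is $a\in B$ such that
\begin{equation}\label{good}
\int_{\Ss^k}|\det\nabla_\omega w(a+r\omega)|\,d\omega\ \ge\ |\Ss^k|
\end{equation}
for every $r>0$ such that $\partial B_r(a)$ contains no singular point of $w$.
\end{proposition}

The proof is given in Section~\ref{sec:proofcentre}. It is enough to work with regular maps, by the following fact from \cite{BZ}. We recall the argument because we need to preserve the boundary values.

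\begin{lemma}\label{lem:dense}
Regular maps are dense in $\cA_p(k+1)$ for the norm of $W^{1,p}(B)$.
\end{lemma}

\begin{proof}
After a small dilation, $w=u_*$ near $\partial B$. Mollifying and patching, we obtain smooth $\RR^{k+1}$-valued maps $w_j$ that equal $u_*$ near $\partial B$ and outside $B$, and that converge to $w$ in $W^{1,p}(B)$ and a.e.

For $\eta\in B_{1/4}$, let $R_\eta$ be the retraction of $\RR^{k+1}\setminus\{\eta\}$ onto $\Ss^k$ along the rays issuing from $\eta$. It satisfies $|\nabla R_\eta(y)|\le C/|y-\eta|$. Put $A_j=\{|w_j|<1/2\}$, so that $|A_j|\to0$. Since $p<k+1$,
\[
\int_{B_{1/4}}\int_{A_j}|\nabla(R_\eta\circ w_j)|^p\,dy\,d\eta\le C\int_{A_j}|\nabla w_j|^p\,dy\to0 .
\]
By Sard's theorem, we can choose regular values $\eta_j$ of $w_j$ for which the inner integral tends to $0$. Then $R_{\eta_j}\circ w_j$ is regular. Outside $A_j$ the retractions are uniformly smooth, and they fix $\Ss^k$. Hence a subsequence of $R_{\eta_j}\circ w_j$ converges to $w$ in $W^{1,p}(B)$.
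\end{proof}

We next record the effect of moving the centre. For $R\ge2$ and $|a|\le1$, let
\[
\Gamma_R(a)=\int_{B_R(0)}|y|^{-p}\,dy-\int_{B_R(a)}|y|^{-p}\,dy .
\]
This is a smooth radial function of $a$ which vanishes at $0$. Its Laplacian is
\[
p\int_{\partial B_R(a)}|y|^{-p-2}\,y\cdot\nu,
\]
and $y\cdot\nu\ge R-1$ on $\partial B_R(a)$. Therefore
\begin{equation}\label{Gamma}
\Gamma_R(a)\ge0,\qquad \Gamma_2(a)\ge c|a|^2 .
\end{equation}
If a locally integrable function $\Phi$ equals $|y|^{-p}$ outside $B$, then, as $B\subset B_R(a)$,
\begin{equation}\label{shift}
\int_B(\Phi-|y|^{-p})\,dy=\Gamma_R(a)+\int_{B_R(a)}(\Phi-r^{-p})\,dy .
\end{equation}

\subsection{Stability for $k\le p<k+1$}

\begin{proposition}\label{prop:slice}
Let $s=\min\{p,2\}$. Every $w\in\cA_p(k+1)$ satisfies
\begin{align}
\int_B\Big(\cJ(\nabla w)^{p/k}-|y|^{-p}\Big)dy&\ \ge\ 0,\label{jac}\\
\int_B\Big(\big(|\nabla w|^2/k\big)^{p/2}-|y|^{-p}\Big)dy&\ \ge\ c\,\|w-u_*\|^2_{L^s(B)} .\label{slice}
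\end{align}
\end{proposition}

We need an elementary inequality. For $T,t\ge0$, define
\[
F(T,t)=(T^2+t^2/k)^{p/2}-1-\frac pk(T^k-1),\qquad G(T)=T^p-1-p(T-1).
\]

\begin{lemma}\label{lem:elem}
We have $F\geq0$ and $G\ge0$. For every $\eps>0$ there is $C_\eps$ such that
\[
\min\{t,t^2\}\le C_\eps F(T,t)+\eps\,G(T).
\]
\end{lemma}

\begin{proof}
Convexity gives $G\ge0$ and $F(T,0)\geq0$. Hence $F\ge F_0:=(T^2+t^2/k)^{p/2}-T^p\ge0$.

Suppose $p\ge2$. Then $F_0\ge c(T^{p-2}t^2+t^p)$, which settles the case $T\ge1/2$. If $T<1/2$, then $G(T)\ge G(1/2)>0$, and we use $t^2\le\eps G(1/2)+C_\eps t^p$.

Suppose $p<2$. Then $k=1$ and $F=F_0+G$. If $T\le2$, concavity gives
\[
F_0\ge(4+t^2)^{p/2}-2^p\ge c\min\{t,t^2\}.
\]
If $2<T\le t$, then $F_0\ge ct^p\ge ct$. If $T>2$ and $t<T$, then $G(T)\ge G(2)(T-1)\ge ct$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
By Lemma~\ref{lem:dense} we may assume that $w$ is regular. Let $a$ be given by Proposition~\ref{prop:centre}.

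We have $\cJ(\nabla w)\ge r^{-k}|\det\nabla_\omega w|$ and $p/k\ge1$. By \eqref{good} and Jensen's inequality, the mean of $\cJ(\nabla w)^{p/k}$ over $\partial B_r(a)$ is at least $r^{-p}$ for a.e.\ $r$. So \eqref{jac} follows from \eqref{shift} and \eqref{Gamma}.

Let $\delta$ denote the left-hand side of \eqref{slice}. Put
\[
T=\frac{|\nabla_\omega w|}{\sqrt k},\qquad t=r|\partial_rw|,\qquad v=w-u_a,\qquad
\langle f\rangle=\int_{B_2(a)}f\,r^{-p}\,dy .
\]
Then \eqref{shift} reads
\begin{equation}\label{delta}
\delta=\Gamma_2(a)+\big\langle(T^2+t^2/k)^{p/2}-1\big\rangle .
\end{equation}
Since $T^k\ge|\det\nabla_\omega w|$, inequality \eqref{good} gives $\langle T^k-1\rangle\ge0$. Hence
\begin{equation}\label{Fbound}
c|a|^2+\langle F(T,t)\rangle\le\delta .
\end{equation}
The tangential divergence of $w$ on $\Ss^k$ is at most $kT$, and its integral equals $k\int_{\Ss^k}w\cdot\omega$. Since $w\cdot\omega=1-|v|^2/2$, we get $\langle T-1\rangle\ge-\frac12\langle|v|^2\rangle$. Together with \eqref{delta}, this yields
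\begin{equation}\label{Gbound}
\langle G(T)\rangle\le\delta+\frac p2\langle|v|^2\rangle .
\end{equation}

We now apply Lemma~\ref{lem:hardy}(b) to $v$ on each ray, with $d=k+1-p$ and $R=2$. Note that $\partial_rv=\partial_rw$, and that $|v|=|u_*-u_a|\le|a|$ on $\partial B_2(a)$. Using Lemma~\ref{lem:elem}, \eqref{Fbound} and \eqref{Gbound}, we find
\[
\langle|v|^2\rangle\le C|a|^2+C\langle\min\{t,t^2\}\rangle\le C'_\eps\,\delta+C\eps\langle|v|^2\rangle .
\]
The quantity $\langle|v|^2\rangle$ is finite because $p<k+1$. Choosing $\eps$ small, we obtain $\langle|v|^2\rangle\le C\delta$, and so $\|w-u_a\|_{L^s(B)}^2\le C\delta$.

Finally, $|u_a-u_*|\le2|a|/|y|$ and $s<k+1$. Hence $\|u_a-u_*\|^2_{L^s(B)}\le C|a|^2\le C\delta$, and \eqref{slice} follows.
\end{proof}

\section{An averaging-type decomposition of $E_p$}\label{sec:average}

Let $1<p<n$, let $k$ be the integer part of $p$, and put $m=n-1$. If $k=m$, Theorem~\ref{thm:main} is just \eqref{slice}. We therefore assume $k<m$. Note that $p<k+1\le2k$.

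\subsection{An integrand that can be averaged}

For $\theta\in(0,1)$ and a linear map $\xi$ with values in a $k$-dimensional space, define
\[
W(\xi)=(1-\theta)\,\cJ(\xi)^{p/k}+\theta\,\big(|\xi|^2/k\big)^{p/2}.
\]
We identify a subspace with the orthogonal projection onto it, and write $\EE$ for the mean over a Grassmannian.

\begin{lemma}\label{lem:average}
There is $\theta=\theta(m,k)\in(0,1)$ such that every linear map $\xi$ with values in $\RR^m$ satisfies
\[
\EE_L\,W(L\xi)\le\big(|\xi|^2/m\big)^{p/2},
\]
where $L$ ranges over the $k$-planes of $\RR^m$.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $A=\xi\xi^t$ has trace $m$. Let $A_L$ be the compression of $A$ to $L$, and let $\lambda_L=\frac1k\tr A_L$. Then $\EE\lambda_L=1$. The function $x\mapsto x^{p/2k}$ is concave and increasing, so it suffices to prove
\begin{equation}\label{poly}
(1-\theta)\,\EE\det A_L+\theta\,\EE\lambda_L^k\le1 .
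\end{equation}
For $k=1$ this is an equality for every $\theta$.

Let $k\ge2$, and let $e_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues of $A$. In any orthonormal basis, the principal minors of order $k$ add up to $e_k(A)$. Averaging over bases gives $\EE\det A_L=e_k(A)/\binom mk$. By Maclaurin's inequalities,
\[
\EE\det A_L\le\Big(\frac{e_2(A)}{\binom m2}\Big)^{k/2}\le\frac{e_2(A)}{\binom m2}=1-\frac{|A-I|^2}{m(m-1)} .
\]
On the other hand, $0\le\lambda_L\le m/k$ and $|\lambda_L-1|\le|A-I|$. Taylor's formula and $\EE\lambda_L=1$ give $\EE\lambda_L^k\le1+C|A-I|^2$. So \eqref{poly} holds for small $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\theta$ as in Lemma~\ref{lem:average}. Let $P$ range over the $(k+1)$-planes of $\RR^n$. For $\omega\in\Ss^{m}$ with $P\omega\neq0$, put
\[
\pi_P(\omega)=\frac{P\omega}{|P\omega|}.
\]
The differential of $\pi_P$ at $\omega$ is $|P\omega|^{-1}L$, where $L$ is the $k$-plane $P\cap\omega^\perp$. The constant $c_0=\EE_P|P\omega|^{-p}$ does not depend on $\omega$, and it is finite because $p<k+1$.

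The rotations fixing $\omega$ preserve $|P\omega|$ and act transitively on the $k$-planes of $\omega^\perp$. Hence $L$ is uniformly distributed among these planes and is independent of $|P\omega|$. By Lemma~\ref{lem:average}, every linear map $\xi:\RR^n\to\omega^\perp$ satisfies
\begin{equation}\label{avg}
\EE_P\,W\big(d\pi_P(\omega)\,\xi\big)=c_0\,\EE_L\,W(L\xi)\le c_0\,m^{-p/2}|\xi|^p .
\end{equation}

Let $u\in\cA_p(n)$. By Fubini's theorem, for a.e.\ $P$ we have $Pu\ne0$ a.e.\ and $|\nabla u|/|Pu|\in L^p_{\rm loc}$. For such $P$, the maps $Pu/(|Pu|^2+\eps^2)^{1/2}$ have gradients bounded by $|\nabla u|/|Pu|$. Letting $\eps\to0$, we see that $\pi_P\circ u\in W^{1,p}_{\rm loc}$ and that the chain rule holds.

Write $x=y+z$ with $y\in P$ and $z\in P^\perp$. For a.e.\ $z$ with $|z|<1$, the slice
\[
w_{P,z}(y)=\pi_P(u(y+z))
\]
is a $W^{1,p}_{\rm loc}$ map from $P$ to its unit sphere. It equals $y/|y|$ for $|y|>\rho:=(1-|z|^2)^{1/2}$. Thus, after a dilation, it belongs to $\cA_p(k+1)$. Define
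\[
\delta_{P,z}=\int_{|y|<\rho}\big(W(\nabla w_{P,z})-|y|^{-p}\big)\,dy .
\]
We use \eqref{avg} with $\xi=\nabla u(x)$, and discard the derivatives in the $z$ directions, which does not increase $W$. Since $\EE_P|Px|^{-p}=c_0|x|^{-p}=c_0m^{-p/2}|\nabla u_*|^p$, we obtain
\begin{equation}\label{sum}
\EE_P\int_{|z|<1}\delta_{P,z}\,dz\ \le\ c_0\,m^{-p/2}\,\delta_p(u).
\end{equation}

Add $1-\theta$ times \eqref{jac} to $\theta$ times \eqref{slice}, and rescale. This shows that $\delta_{P,z}\ge0$ and
\[
\int_{|y|<\rho}\Big|w_{P,z}-\frac y{|y|}\Big|^s dy\le C\rho^{k+1}\big(\rho^{p-k-1}\delta_{P,z}\big)^{s/2}\le C\,\delta_{P,z}^{s/2}.
\]
As $s\le2$, H\"older's inequality and \eqref{sum} give $\delta_p(u)\geq0$ and
\[
\EE_P\int_B|\pi_P\circ u-\pi_P\circ u_*|^s\,dx\le C\,\delta_p(u)^{s/2}.
\]
By symmetry, $\EE_P\,\pi_P(\omega)=c_1\omega$ with $c_1=\EE_P|P\omega|>0$. Therefore
\[
c_1^s\,|u-u_*|^s\le\EE_P|\pi_P\circ u-\pi_P\circ u_*|^s
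\]
at a.e.\ point, and the theorem follows. \qed

\section{On the optimal constants for the Dirichlet energy}\label{sec:sharp}

In this section $p=2$, $n\ge3$, $m=n-1$ and $\delta=\delta_2(u)$. We have $-\Delta u_*=m|x|^{-2}u_*$ and $2u_*\cdot(u-u_*)=-|u-u_*|^2$. Expanding the energy therefore gives
\begin{equation}\label{expand}
\int_B|\nabla u-\nabla u_*|^2\,dx=\delta+m\int_B\frac{|u-u_*|^2}{|x|^2}\,dx .
\end{equation}

\subsection{Dimension three}

Assume first that $u$ is regular. Let $a$ be its good centre and put $v=u-u_a$. By \eqref{good}, for a.e.\ $r$,
\[
h(r):=\int_{\Ss^2}|\nabla_\omega u|^2\,d\omega-8\pi\ \ge\ 0 .
\]
We apply \eqref{shift} to $\Phi=|\nabla u|^2/2$, use $\Gamma_R\ge0$ and let $R\to\infty$. This gives
\[
\int_{\RR^3}|\partial_rv|^2\,dx+\int_0^\infty h\,dr\le\delta .
\]
The computation leading to \eqref{expand}, carried out on a sphere, gives
\[
\int_{\Ss^2}|\nabla_\omega v|^2\,d\omega=h+2\int_{\Ss^2}|v|^2\,d\omega.
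\]
Since $v=O(1/r)$ at infinity, Lemma~\ref{lem:hardy}(a) with $d=1$ yields $\int|v|^2r^{-2}\,dx\le4\int|\partial_rv|^2\,dx$. Hence
\[
\int_{\RR^3}|\nabla v|^2\,dx\le9\int_{\RR^3}|\partial_rv|^2\,dx+\int_0^\infty h\,dr\le9\delta .
\]
For general $u$, we approximate by Lemma~\ref{lem:dense}, extract a convergent subsequence of centres, and use Fatou's lemma. This proves the inequality in Theorem~\ref{thm:sharp}(i). It implies \eqref{conj} because the integral there is continuous in $a$.

\subsection{A nonlinear Hardy decomposition for $n\ge4$}

Here $r=|x|$, $\omega=u_*(x)$ and $v=u-u_*$.

\begin{proposition}\label{prop:nonlinear}
Let $n\ge4$, and let $\psi\in C^1((0,1])$ be bounded, with $0\le r\psi'\le3\psi$. Then every $u\in\cA_2(n)$ satisfies
\[
\delta\ \ge\ \int_B\big[(n-4)\psi+r\psi'-\psi^2\big]\frac{|v|^2}{r^2}\,dx .
\]
\end{proposition}

\begin{proof}
We split the gradient in a frame adapted to $u$. The matrix $\nabla u=(\partial_ju_i)$ has range in $u^\perp$. Put $b=(\nabla u)u$, and write the restriction of $\nabla u$ to $u^\perp$ as
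\[
\frac{\dv u}{m}\,I+S+A,
\]
with $S$ symmetric and traceless and $A$ antisymmetric. Then
\[
Q:=|\nabla u|^2-\frac{(\dv u)^2-\tr\big((\nabla u)^2\big)}{m-1}
=|b|^2+\frac m{m-1}|S|^2+\frac{m-2}{m-1}|A|^2 .
\]
The integral of $(\dv u)^2-\tr((\nabla u)^2)$ depends only on the boundary values, and $Q=0$ for $u=u_*$. This gives Lin's identity \cite{Lin}:
\begin{equation}\label{lin}
\delta=\int_BQ\,dx,\qquad Q\ge|b|^2+|S|^2 .
\end{equation}

The density $Q$ does not control $\dv u$. We therefore look for a vector field whose divergence does not involve $\dv u$. Set
\[
z=u\cdot\omega,\qquad\tau=\omega-zu,\qquad\zeta=z(1+z),\qquad
Z=(1-z)\,\omega+\frac{1-z^2}{m}\,u .
\]
Then $\tau\perp u$, $\zeta\le2$, and $|\tau|^2=1-z^2\le2(1-z)=|v|^2$. We compute
\[
u\cdot\nabla z=\tau\cdot b+\frac{1-z^2}{r},\qquad
\omega\cdot\nabla z=z\,\tau\cdot b+\tau\cdot S\tau+\frac{1-z^2}{m}\dv u .
\]
The terms containing $\dv u$ cancel in $\dv Z$, and we get
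\[
\dv Z=\frac{1-z}{r}\Big(m-\frac{2\zeta}m\Big)-\frac{m+2}{m}\,z\,\tau\cdot b-\tau\cdot S\tau,
\qquad Z\cdot\omega=(1-z)\Big(1+\frac\zeta m\Big).
\]
Consequently,
\begin{align*}
\frac m{m+2}\dv\Big(\frac\psi rZ\Big)
={}&\frac{1-z}{r^2}\Big[(m-3)\psi+r\psi'+\frac{2-\zeta}{m+2}\,(3\psi-r\psi')\Big]\\
&-\frac\psi r\Big[z\,\tau\cdot b+\frac m{m+2}\,\tau\cdot S\tau\Big].
\end{align*}
The term containing $2-\zeta$ is nonnegative. By the Cauchy--Schwarz inequality, the square of the last bracket is at most
\[
(z^2|\tau|^2+|\tau|^4)(|b|^2+|S|^2)\le|v|^2Q .
\]
Since $1-z=|v|^2/2$ and $m-3=n-4$, we arrive at the pointwise inequality
\[
Q+\frac{2m}{m+2}\dv\Big(\frac\psi rZ\Big)\ \ge\ \big[(n-4)\psi+r\psi'-\psi^2\big]\frac{|v|^2}{r^2}
+\Big(\sqrt Q-\frac{\psi|v|}{r}\Big)^2 .
\]
The field $\psi Z/r$ is $O(1/r)$, its gradient is $O(|\nabla u|/r+1/r^2)$, and it vanishes on $\partial B$. Hence it belongs to $W^{1,1}_0(B)$. We integrate over $B$ and use \eqref{lin}.
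\end{proof}

For $n\ge5$ we take $\psi=(n-4)/2$. This gives the first inequality in Theorem~\ref{thm:sharp}(ii). The second follows from \eqref{expand}, because $(n-4)^2+4m=(n-2)^2+8$.

For $n=4$ we take $\psi=1/(2\log(e/r))$, and obtain
\[
\delta\ge\frac14\int_B\frac{|v|^2}{r^2\log^2(e/r)}\,dx .
\]
Since $|v|\le2$, it follows that
\[
\int_B\frac{|v|^2}{r^2}\,dx\le4\delta\log^2(e/\rho)+C\rho^2\qquad\text{for every }\rho\in(0,1].
\]
We choose $\rho=\min\{1,\sqrt\delta\}$ and use \eqref{expand}. This proves the inequality in Theorem~\ref{thm:sharp}(iii).

\subsection{Optimality}

Fix a unit vector $e_1$ and let $X(\omega)=e_1-(e_1\cdot\omega)\omega$. Then $|\nabla_\omega X|^2=|X|^2+m(e_1\cdot\omega)^2$, so that
\[
\int_{\Ss^m}|\nabla_\omega X|^2=2\kappa,\qquad\text{where }\kappa=\int_{\Ss^m}|X|^2.
\]
Let $f$ be a Lipschitz function of $r$ that vanishes near $0$ and for $r\ge1$, and suppose that $\mu:=|f|+r|f'|\le1$. Put
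\[
u^f=\frac{u_*+fX}{|u_*+fX|},\qquad I_0=\int_0^1f^2r^{n-3}\,dr,\qquad I_1=\int_0^1(f')^2r^{n-1}\,dr .
\]
Then $v=u^f-u_*$ satisfies $v=fX+O(\mu^2)$ and $\nabla v=\nabla(fX)+O(\mu^2/r)$. By \eqref{expand}, up to errors of size $O(\int_0^1\mu^3r^{n-3}\,dr)$,
\begin{equation}\label{test}
\int_B\frac{|v|^2}{r^2}\approx\kappa I_0,\qquad
\int_B|\nabla v|^2\approx\kappa(I_1+2I_0),\qquad
\delta_2(u^f)\approx\kappa\big(I_1+(3-n)I_0\big).
\end{equation}

Fix $f\in C_c^\infty(0,1)$, apply \eqref{test} to $tf$, and let $t\to0$. The infimum of $I_1/I_0$ over such $f$ is the Hardy constant $(n-2)^2/4$. Hence the quotients of $\delta_2$ by the first two integrals in \eqref{test} come arbitrarily close to
\[
\frac{(n-4)^2}4\qquad\text{and}\qquad\frac{(n-4)^2}{(n-2)^2+8},
\]
respectively. This proves the optimality in (ii).

The second number equals $1/9$ for $n=3$ and $0$ for $n=4$. We check that translations do not improve it in these dimensions. For $n\le4$, no directional derivative of $\nabla u_*$ lies in $L^2(B)$. By Fatou's lemma,
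\[
\|\nabla u_a-\nabla u_*\|_{L^2(B)}/|a|\to\infty\qquad\text{as }a\to0,
\]
and this norm is bounded below when $a$ stays away from $0$. So if $\|\nabla u^{tf}-\nabla u_{a_t}\|_{L^2(B)}=O(t)$, then $a_t=o(t)$. On an annulus containing the support of $f$ we then have $\nabla u_{a_t}-\nabla u_*=o(t)$. Therefore
\[
\inf_a\|\nabla u^{tf}-\nabla u_a\|_{L^2(B)}\ge\|\nabla u^{tf}-\nabla u_*\|_{L^2(B)}-o(t).
\]
It follows that \eqref{conj} fails for $c>1/9$ when $n=3$, and for every $c>0$ when $n=4$.

Finally, let $n=4$, let $\rho$ be small, and put $\Lambda=\log(1/\rho)$. Take
\[
f(r)=\frac{\rho^2}{r}\sin\frac{\pi\log r}{\Lambda}\quad\text{for }\rho\le r\le1,\qquad f=0\text{ elsewhere}.
\]
Then $I_0=\rho^4\Lambda/2$ and $I_1-I_0=\pi^2\rho^4/(2\Lambda)$, and the errors in \eqref{test} are $O(\rho^5)$. Thus $\delta$ is of order $\rho^4/\Lambda$, while $\int_B|\nabla v|^2$ is of order $\rho^4\Lambda$, that is, of order $\delta\log^2\delta$. This completes the proof of Theorem~\ref{thm:sharp}. \qed

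\section{Proof of Proposition~\ref{prop:centre}}\label{sec:proofcentre}

Let $a_1,\dots,a_N\in B$ be the singular points of $w$, and let $\sigma=|\Ss^k|$. Let $D$ be the vector field dual to the pull-back of the volume form of $\Ss^k$. That is,
\[
D\cdot e_0=\det\big(w,(\nabla w)e_1,\dots,(\nabla w)e_k\big)
\]
for every positively oriented orthonormal basis $(e_0,\dots,e_k)$.

Away from the $a_i$, the field $D$ is smooth and divergence free. Its flux through a small sphere around $a_i$ is $\sigma d_i$, where $d_i\in\mathbb Z$ is the degree of $w$ at $a_i$. Since $w=u_*$ outside $B$,
\begin{equation}\label{total}
d_1+\dots+d_N=1 .
\end{equation}
The left-hand side of \eqref{good} equals $\int_{\partial B_r(a)}|D\cdot\nu|$.

Suppose that none of the points $a_i$ has the required property. Then each $a_i$ is the centre of a ball $B^i$ whose boundary contains no singular point and satisfies
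\[
\int_{\partial B^i}|D\cdot\nu|<\sigma .
\]
Let $\Sigma$ be the union of the spheres $\partial B^i$. Their centres are distinct, so any two of them meet in an $\mathcal H^k$-null set.

Let $\mathcal F$ be the finite family of sets obtained from the $B^i$ by taking unions and differences. For $A\in\mathcal F$, the function $1_A$ is locally constant outside $\Sigma$. Its jump $[1_A]$ across $\Sigma$ is defined $\mathcal H^k$-a.e. Put
\[
K(A)=\int_\Sigma\big|[1_A]\big|\,|D\cdot\nu|\,d\mathcal H^k,\qquad d(A)=\sum_{a_i\in A}d_i .
\]
We call $A$ \emph{light} if $K(A)<\sigma$. Each $B^i$ is light. We use two properties of light sets.

\medskip
\noindent\emph{A light set has $d(A)=0$.} Indeed, the divergence theorem gives $\sigma|d(A)|\le K(A)$, and $d(A)$ is an integer.

\medskip
\noindent\emph{If $A$ and $A'$ are light, then $A\setminus A'$ or $A'\setminus A$ is light.} Let $g=1_A-1_{A'}$. Its positive and negative parts are $g_+=1_{A\setminus A'}$ and $g_-=1_{A'\setminus A}$, and
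\[
\big|[g_+]\big|+\big|[g_-]\big|=\big|[g]\big|\le\big|[1_A]\big|+\big|[1_{A'}]\big| .
\]
Therefore $K(A\setminus A')+K(A'\setminus A)\le K(A)+K(A')<2\sigma$.

\medskip
Consider the $N$-tuples $(A_1,\dots,A_N)$ of light sets whose union contains all the singular points. There are finitely many of them, and $(B^1,\dots,B^N)$ is one. Choose one for which the sum of the volumes of the $A_j$ is smallest.

Suppose that a singular point lies in $A_i\cap A_j$ with $i\ne j$. This point is not on $\Sigma$, so $A_i\cap A_j$ has positive volume. By the second property, we can replace $A_i$ by $A_i\setminus A_j$, or $A_j$ by $A_j\setminus A_i$, and keep all the sets light. The union is unchanged and the sum of the volumes decreases, which is impossible.

Hence each singular point lies in exactly one of the $A_j$. By the first property,
\[
d_1+\dots+d_N=d(A_1)+\dots+d(A_N)=0 .
\]
This contradicts \eqref{total}. \qed

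\appendix
\section{Hardy's decomposition on a ray}

Part (a) below is the decomposition of \cite[Lemma A.1]{INSZ} for the positive function $r^{-d/2}$, with the boundary term retained. Part (b) is a variant for bounded functions, which also covers energies of subquadratic growth.

\begin{lemma}\label{lem:hardy}
Let $d,R>0$, and let $f$ be a locally absolutely continuous vector-valued function on $(0,R]$ with $|f|\le2$. Put $t=r|f'|$.
\begin{enumerate}
\item[\rm(a)] With $g=r^{d/2}f$,
\[
\int_0^Rt^2\,r^{d-1}\,dr+\frac d2R^d|f(R)|^2=\frac{d^2}4\int_0^R|f|^2r^{d-1}\,dr+\int_0^Rr|g'|^2\,dr .
\]
\item[\rm(b)] With $C_d=\max\{4,2/d\}$,
\[
\frac d2\int_0^R|f|^2r^{d-1}\,dr\le R^d|f(R)|^2+C_d\int_0^R\min\{t,t^2\}\,r^{d-1}\,dr .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we use the identity
\[
t^2r^{d-1}+\frac d2\big(r^d|f|^2\big)'=\frac{d^2}4|f|^2r^{d-1}+r|g'|^2 .
\]
For (b), we use
\[
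d\,|f|^2r^{d-1}\le\big(r^d|f|^2\big)'+2t|f|\,r^{d-1},\qquad 2t|f|\le\frac d2|f|^2+C_d\min\{t,t^2\}.
\]
The last inequality is Young's inequality if $t\le1$, and follows from $|f|\le2$ if $t>1$. In both cases we integrate over $(\rho,R)$ and let $\rho\to0$, noting that $\rho^d|f(\rho)|^2\to0$.
\end{proof}

\end{document}
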